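\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\def\Z{\mathbb Z}
\def\A{\mathcal A}
\def\C{\mathcal C}
\def\D{\mathcal D}
\def\M{\mathcal M}
\def\T{\mathcal T}
\def\e{\varepsilon}
\def\ric{\mathrm{Ric}}
\def\Rm{\mathrm{Rm}}
\def\vol{\mathrm{vol}}
\def\capa{\mathrm{cap}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\title[A sharp remainder term for min-max surfaces]{A sharp remainder term for the area of min-max surfaces in three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By theorems of Marques--Neves and Song, a closed three-manifold with scalar curvature at least $6$ contains an embedded minimal surface of index at most one and area at most $4\pi$, and only the unit sphere needs the full $4\pi$. We add a remainder term to this inequality. If the least such area is $4\pi-\e$, the manifold contains an isometric copy of the complement of a set of capacity $O(\e)$ in a three-sphere whose metric is $O(\sqrt\e)$-close to the round one in $H^1$. Both exponents are optimal. Nothing is assumed about Ricci curvature, diameter, volume or topology.
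\end{abstract}

\maketitle

\section{Introduction}

A positive lower bound on the scalar curvature $R$ of a closed three-manifold forces it to contain a small minimal surface. Marques and Neves \cite{MN} showed that if a metric $g$ on $S^3$ has $\ric>0$ and $R\ge6$, then its width $W(S^3,g)$ with respect to sweepouts by spheres is at most $4\pi$, with equality only for the round metric. They conjectured, and Song \cite{Song} proved, that every closed three-manifold with $R\geq 6$ other than the unit sphere contains an embedded minimal surface of index at most one and area less than $4\pi$. In this paper we find how much area must be lost when the metric is not round.

We first say how roundness is measured. Let $\bar g$ be the unit round metric on $S^3$, which we use to define all norms on $S^3$. The capacity of a compact set $Z\subset S^3$ is
$$\capa(Z)=\inf\{\|\zeta\|_{H^1}^2:\zeta\ge1\text{ near }Z\}.$$
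A {\it spherical model} of a closed connected three-manifold $(M,g)$ is a pair $(\hat g,Z)$ such that $Z\subset S^3$ is compact, $\hat g$ is a smooth metric on $S^3$ with $|\hat g-\bar g|\le1/2$, and $(S^3\setminus Z,\hat g)$ is isometric to an open subset of $(M,g)$. There is always the trivial model $(\bar g,S^3)$. Set
$$\D(M,g)=\inf_{(\hat g,Z)}\Big(\|\hat g-\bar g\|_{H^1}^2+\capa(Z)\Big).$$
This number vanishes only for the unit sphere (Lemma \ref{zero}). The next two theorems, proved in Section \ref{stability}, therefore contain the inequalities and rigidity statements above. In both, $c>0$ is a universal constant.

\begin{thm}\label{main1}
If $g$ is a metric on $S^3$ with $\ric>0$ and $R\ge6$, then
$$W(S^3,g)\le4\pi-c\,\D(S^3,g).$$
\end{thm}

\begin{thm}\label{main2}
Every closed connected three-manifold $(M,g)$ with $R\ge6$ contains a closed embedded minimal surface $\Sigma$, of index zero or one, with
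$$|\Sigma|\le4\pi-c\,\D(M,g).$$
\end{thm}

Let $\A(M,g)$ be the infimum of the areas of the closed embedded minimal surfaces of index at most one. Neither term of $\D$ can be raised to a smaller power (Section \ref{examples}):

\begin{thm}\label{main3}
There are $c>0$ and two families of non-round metrics on $S^3$, with $R\ge6$ and $\A\to4\pi$, such that:
\begin{itemize}
\item[(i)] in the first family $\ric>0$, $W=\A$, and every spherical model with $\capa(Z)\le c$ has $\|\hat g-\bar g\|^2_{H^1}\ge c(4\pi-\A)$;
\item[(ii)] in the second family every spherical model has $\capa(Z)\ge c(4\pi-\A)$.
\end{itemize}
\end{thm}

The question of stability for the width inequality was raised by Marques and Neves (see \cite{Sormani}). Bamler and M\'aximo \cite{BM} proved qualitative $C^0$ stability, with no excluded set, under positive sectional curvature. Under a scalar curvature bound alone, wells and drawstrings obstruct the usual notions of convergence (\cite{Sweeney}, \cite{KX}). Dong and Song \cite{DS} overcame this for the Positive Mass Theorem by removing a set of small boundary area. Stufflebeam and Sweeney \cite{SS} proved the corresponding statement for rotationally symmetric spheres of bounded diameter. Our estimate gives it in general, with a rate.

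\begin{cor}\label{main4}
For every $\eta>0$ there is $C_\eta$ with the following property. Suppose $(M,g)$ is closed and connected, $R\ge6$, and $\A(M,g)\ge4\pi-\e$ with $0<\e\le1/C_\eta$. Then there is a compact connected smooth region $Y\subset M$ with
$$|\partial Y|\le C_\eta\,\e^2,$$
and an embedding $\Phi:Y\to S^3$ with $|\Phi_*g-\bar g|\le\eta$ and $\vol(S^3\setminus\Phi(Y))\le\eta$, under which the length metric of $Y$ differs from the spherical distance by at most $\eta$. The exponent $2$ is optimal.
\end{cor}

\begin{rmk}
We do not compute $c$. Also, when $M=S^3$ and the Ricci curvature is not positive, we do not prove that the surface in Theorem \ref{main2} can be chosen to be a sphere, as it can in \cite[Theorem 1.2]{MN}.
\end{rmk}

The starting point is the idea of \cite{MN} that the width decreases at rate at most $16\pi$ under Ricci flow. That argument stops when a stable sphere appears. In Sections \ref{minmax} and \ref{extinction} we introduce a width for which it continues, even through surgeries. The flow then lives almost as long as that of the unit sphere. In Section \ref{integral} we deduce from Perelman's monotonicity formula \cite{P1} that it is almost Einstein in a weighted $L^2$ sense. In Section \ref{stability} we integrate this estimate back to time zero. Integrating the Ricci curvature along the flow to control the initial metric outside a small set is an idea found in Lee, Naber and Neumayer \cite{LNN}, under an entropy assumption.

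\section{Min-max surfaces and tangles}\label{minmax}

Surfaces are closed, connected and embedded unless stated otherwise. The mean curvature $H$ of a boundary is taken with respect to the outward normal, so it is positive for small balls.

In this section $M$ is closed and connected, $H_2(M;\Z_2)=0$, and $R\ge\kappa>0$. Every surface then separates $M$. Put $a_0=16\pi/\kappa$. By \cite[Proposition A.1]{MN} and the Gauss equation, a stable minimal surface is a sphere of area at most $a_0/2$, and a minimal surface of index one satisfies
\begin{equation}\label{hersch}
\int_\Sigma\big(R-\ric(\nu,\nu)\big)\le16\pi,\qquad\int_\Sigma R\le32\pi.
\end{equation}

Let $P$ denote perimeter. The space $\C_b$ of sets with $P\le b$ is compact in $L^1$. We write $A\sim_bB$ if $A$ and $B$ lie in the same connected component of $\C_b$. We use Montezuma's min-max theorem in the following form.

\begin{thm}[{\cite[Theorem B]{Mo}}]\label{monte}
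Let $U\subset M$ be a compact smooth region, possibly empty, with $H(\partial U)>0$ and with $M\setminus U$ nonempty and connected. There is a minimal surface $\Sigma\not\subset U$ such that $|\Sigma|\le b$ whenever $\Omega_0\sim_bM\setminus\Omega_1$ for some $\Omega_0,\Omega_1\Subset\mathrm{int}\,U$.
\end{thm}

In \cite{Mo} the area is bounded by the width of the fundamental class, computed using only the slices that meet $\overline{M\setminus U}$. The passage from continuous to discrete sweepouts is also carried out there. To see that this width is at most $b$, fix $\delta>0$ and approximate $\Omega_0,\Omega_1$ by smooth regions in $\mathrm{int}\,U$. Join $\Omega_0$ to $M\setminus\Omega_1$ by an $L^1$-fine chain in $\C_{b+\delta}$. Interpolation (\cite[Lemma A.1]{ZZ} and \cite[Theorem 14.1]{MN2}) turns the chain into a mass-continuous path of cycles of mass at most $b+2\delta$. Complete the path with the level sets of Morse functions on $\Omega_0$ and $\Omega_1$. These last slices are not counted.

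Call a set {\it stable} if it is bounded by finitely many disjoint stable minimal spheres. This includes $\emptyset$ and $M$.

\begin{lemm}\label{descent}
Let $O$ be a finite union, possibly empty, of smooth regions $O_i$, each of which is stable or has $H(\partial O_i)<0$. If $\Omega\supset O$ and $b>P(\Omega)$, there is a stable set $\Omega^*\supset O$ with $\Omega^*\sim_b\Omega$.
\end{lemm}

\begin{proof}
Let $\Omega^*$ minimize $P$ on the component of $\Omega$ in the compact space $\{\Omega'\in\C_b:\Omega'\supset O\}$. Suppose that $\Omega'$ agrees with $\Omega^*$ outside a very small ball $B_r$ and has less perimeter. Removing a subset of a small ball from $O_i$ cannot lower its perimeter, so
$$P(\Omega'\cup O_i)\le P(\Omega')+P(O_i)-P(\Omega'\cap O_i)\le P(\Omega').$$
We may thus assume $\Omega'\supset O$. The sets $\Omega^*\cup B_\rho$ and $\Omega'\cup B_\rho$, $0\le\rho\le r$, join $\Omega^*$ to $\Omega'$ in $\C_b$, which is a contradiction.

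Hence $\partial\Omega^*$ is locally area-minimizing, and so it is smooth and minimal. Its components that miss $O$ are stable by the choice of $\Omega^*$. By the maximum principle, the others are boundary components of stable regions $O_i$.
\end{proof}

The next definition adapts a notion of Robertson and Seymour \cite{RS} from graph theory. A {\it tangle of order $a$} is a family $\T$ of sets of perimeter less than $a$, called {\it small}, such that:
\begin{itemize}
\item[(t1)] $\emptyset$ is small, and if $P(\Omega)<a$ exactly one of $\Omega$, $M\setminus\Omega$ is small;
\item[(t2)] if $A\sim_bB$ with $b<a$ and $A$ is small, so is $B$;
\item[(t3)] if $P(A)+P(B)<a$, then $A\cup B$ is small if and only if both $A$ and $B$ are.
\end{itemize}
A tangle restricts to a tangle of any lower order. Let $\omega(M,g)$ be the supremum of the orders of tangles. A {\it pocket} of $\T$ is a small closed region bounded by one stable minimal sphere. A minimal surface is {\it visible} if it is not contained in any pocket.

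\begin{thm}\label{tangle}
Let $\T$ be a tangle of order $a>a_0$.
\begin{itemize}
\item[(i)] There is a visible minimal surface $\Sigma$ of least area. It has index one, and $|\Sigma|\ge a$.
\item[(ii)] There is a tangle $\T^*$ of order $|\Sigma|$ such that every tangle of order greater than $a_0$ with the same pockets as $\T$ is a restriction of $\T^*$.
\item[(iii)] There is a smooth family of regions $\Omega_r$, $|r|\le r_0$, with $\partial\Omega_0=\Sigma$ and $P(\Omega_r)<|\Sigma|$ for $r\ne0$, such that $\Omega_{-r_0}\in\T^*$ and $\Omega_{r_0}\notin\T^*$.
\end{itemize}
If $(M,g)$ has no stable minimal surface, then $\omega(M,g)=\A(M,g)$, and this is the least area of a minimal surface of any index.
\end{thm}

\begin{proof}
{\bf Step 1.} {\it Each component of a small stable set lies in a pocket.}

The component is small by (t3), so its complement is not. That complement is a disjoint union of regions, each bounded by one sphere. By (t3) one of these regions is not small. Its complement is the required pocket.

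\medskip

{\bf Step 2.} {\it The union $K$ of all pockets is a finite disjoint union of pockets.}

This is similar to the construction of the trapped region in \cite{HI}. Stable spheres form a smoothly compact family, by the area bound and the curvature estimates. By (t2) so do the pockets. Hence each pocket lies in a maximal one.

Suppose two maximal pockets meet. Their union is connected, and it is small because $a>a_0$. By Lemma \ref{descent} it lies in a small stable set, hence in a pocket by Step 1. So the two coincide. There are finitely many maximal pockets because their volumes are bounded below.

It follows that $M\setminus K$ is nonempty and connected. Every stable sphere lies in $K$, so every stable set either lies in $K$ or contains $M\setminus K$.

\medskip

{\bf Step 3.} {\it A slight thickening $U$ of $K$ has $H(\partial U)>0$.}

Let $B$ be a maximal pocket. A neighborhood of $\partial B$ is foliated by spheres, on each of which $H>0$, $H<0$ or $H\equiv0$ (see \cite{BBN}; if $\partial B$ is strictly stable, use the first eigenfunction). A nearby leaf outside $B$ bounds a small region containing $B$. If $H<0$ on that leaf, Lemma \ref{descent} and Step 1 give a larger pocket. A stable minimal leaf bounds a larger pocket. An unstable minimal leaf can be pushed outward to have $H<0$. So $H>0$.

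\medskip

{\bf Step 4.} Let $L$ be the infimum of the $b$ for which some subset of $K$ is $\sim_b$ to some superset of $M\setminus K$. Theorem \ref{monte} gives a visible minimal surface of area at most $L$.

Now let $\Sigma$ be any visible minimal surface. It is unstable. Moving it along the first eigenfunction $\phi_1$ of the Jacobi operator gives increasing regions $\Omega_r$, $|r|\le r_0$, with $P(\Omega_r)<|\Sigma|$ for $r\neq0$. Both $\Omega_{r_0}$ and $M\setminus\Omega_{-r_0}$ have $H<0$ and contain $\Sigma$. Apply Lemma \ref{descent} to each of them, with $O=\Omega$. The resulting stable sets are not contained in $K$. Hence, for some $b<|\Sigma|$,
\begin{equation}\label{sides}
\Omega_{-r_0}\sim_b\Omega^-\subset K,\qquad\Omega_{r_0}\sim_b\Omega^+\supset M\setminus K,
\end{equation}
with $\Omega^\pm$ stable. Thus $L\le|\Sigma|$.

If $\Sigma$ has a second eigenfunction $\phi_2$ with negative eigenvalue, take $r_0$ small. The normal graphs of $r_0(\cos\theta\,\phi_1+\sin\theta\,\phi_2)$ then join $\Omega_{r_0}$ to $\Omega_{-r_0}$ with areas below $|\Sigma|$, so $L<|\Sigma|$. Therefore $L$ is the least area of a visible surface, and it is attained with index one.

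\medskip

{\bf Step 5.} Let $\T^*$ consist of the sets that are $\sim_b$ to a subset of $K$ for some $b<L$. Property (t2) is clear. Property (t1) follows from Lemma \ref{descent} with $O=\emptyset$ and the definition of $L$.

For (t3), choose $b_1>P(A)$ and $b_2>P(B)$ with $b_1+b_2<L$, and stable sets $A^*\sim_{b_1}A$ and $B^*\sim_{b_2}B$. Union is a continuous map $\C_{b_1}\times\C_{b_2}\to\C_{b_1+b_2}$, so $A\cup B\sim_{b_1+b_2}A^*\cup B^*$. The last set lies in $K$ if $A^*$ and $B^*$ both do, and contains $M\setminus K$ otherwise. This proves (t3), and (iii) follows from \eqref{sides}.

Consider any tangle of order $a'>a_0$ with the same pockets as $\T$. By Step 1 and (t1), a stable set of perimeter less than $a'$ is small exactly when it lies in $K$. So \eqref{sides} and (t2) force $a'\le L$, and Lemma \ref{descent} shows that the tangle is a restriction of $\T^*$. This proves (i) and (ii).

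If there is no stable minimal surface, Steps 4 and 5 apply with $K=\emptyset$. They then need neither an initial tangle nor a lower bound on $a'$. This gives the last assertion.
\end{proof}

\section{Width and extinction time}\label{extinction}

We first follow $\omega$ along a smooth flow.

\begin{lemm}\label{smooth}
Let $g(t)$ be a smooth Ricci flow on a closed connected $M$ with $H_2(M;\Z_2)=0$ and $R\ge\kappa(t)=6/(1-4t)$. Then $\omega(M,g(t))+16\pi t$ is nondecreasing on any interval where $\omega>16\pi/\kappa(t)$.
\end{lemm}

\begin{proof}
Locally in time there is $k$ such that a tangle of order $a$ for $g(t)$ restricts to a tangle of order $ae^{-k|t-t'|}$ for $g(t')$. In particular $\omega$ is continuous.

Fix a tangle $\T$ for $g(t_1)$ of order $a>16\pi/\kappa(t_1)$. For $t$ in an interval around $t_1$, which can be kept fixed as $a$ increases, Theorem \ref{tangle} applies to the restriction of $\T$ to $g(t)$. Let $\T_t$ be the resulting tangle and $\alpha(t)$ its order. If the interval is short, $\T_t$ and $\T$ have the same $g(t')$-pockets. By part (ii), $\T_{t'}$ extends the restriction of $\T_t$ to $g(t')$. Hence $\alpha$ is Lipschitz.

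Take $\Sigma$ and $\Omega_r$ at time $t$. For $t'$ near $t$ we have $\Omega_{-r_0}\in\T_{t'}$ and $\Omega_{r_0}\notin\T_{t'}$, so (t2) gives
$$\alpha(t')\le\max_r|\partial\Omega_r|_{g(t')}.$$
At $t'=t$ equality holds and the maximum is attained only at $r=0$. Wherever $\alpha$ is differentiable, \eqref{hersch} therefore gives
$$\alpha'(t)=-\int_\Sigma\big(R-\ric(\nu,\nu)\big)\ge-16\pi.$$
Since $\omega\ge\alpha$ and $\alpha(t_1)\ge a$, we conclude by letting $a\to\omega(M,g(t_1))$.
\end{proof}

By a {\it neck} we mean a region $S^2\times[-100,100]$ that, after rescaling, is very close in $C^2$ to the cylinder of scalar curvature one. We denote its cross-sections by $S_z$.

\begin{lemm}\label{neck}
A minimal surface of index at most one, possibly one-sided, cannot meet both $S_z$ and $S_{z+40}$.
\end{lemm}

\begin{proof}
Otherwise it crosses two disjoint slabs of length $20$. It is two-sided in both and stable in one of them. By Schoen and Yau \cite{SY}, every point of a compact two-sided stable minimal surface in a region with $R\ge1/2$ is within distance $4\pi/\sqrt3<8$ of its boundary. This fails in the middle of the slab.
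\end{proof}

\begin{lemm}\label{surgery}
Let $(M,g)$ be as in Section \ref{minmax}. Cut $M$ along the central sphere $S_0$ of a neck and cap off both sides by balls. Suppose that $R>2\kappa$ on the neck and the caps, and that $\omega(M)>a_0+2|S_0|$. Then one of the two resulting manifolds, say $M'$, has $\omega(M')\ge\omega(M)$.
\end{lemm}

\begin{proof}
Take a tangle of order $a>a_0+2|S_0|$. Let $B_z$ be the small side of $S_z$, with $z$ oriented so that $B_z$ shrinks as $z$ grows. Let $X=M\setminus B_0$, let $M'$ be $X$ with its cap, and let $B_z'\subset M'$, $z\le0$, be the side of $S_z$ containing the cap.

Declare $\Omega\subset M'$ with $P(\Omega)<a-2|S_0|$ small if $\Omega\cap X$ is small in $M$. We have $P(\Omega\cap X)\le P(\Omega)+|S_0|$, and by (t3) the set $\Omega\cap X$ is small exactly when $(\Omega\cap X)\cup B_0$ is. So this defines a tangle on $M'$. Let $\Sigma'$ be its least visible surface. By Theorem \ref{tangle}(ii) it suffices to prove $|\Sigma'|\ge a$.

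Since $|\Sigma'|>a_0$, \eqref{hersch} shows that $\Sigma'\not\subset B'_{-80}$. By Lemma \ref{neck}, $\Sigma'$ misses $B'_{-40}$, so it is a minimal surface in $M$. If $|\Sigma'|<a$, it lies in a pocket $Q$ of $M$.

If $\partial Q$ met $B_0$, it would lie in $B_{-40}$. Then $M=Q\cup B_{-40}$ would be small, which is impossible. Hence $\partial Q\subset X$, and it bounds a region $Q'\subset M'$ with $Q'\cap X=Q\cap X$. This intersection is small, by (t3) applied to $(Q\cap X)\cup Q$. So $Q'$ is a pocket containing $\Sigma'$, a contradiction.
\end{proof}

Let $(M,g)$ be closed and orientable with $R\ge6$. Perelman's Ricci flow with surgery (\cite{P2}, \cite{KL}) satisfies $R\ge6/(1-4t)$. Given $\Lambda$, if the surgeries are precise enough, each can be described as follows. At times just before the surgery, cut along finitely many disjoint necks and cap off both sides, with $R\ge\Lambda$ on the necks and caps. Each resulting component either converges smoothly to a component of the post-surgery manifold, or has $R\ge\Lambda$ everywhere and is discarded.

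\begin{lemm}\label{topology}
If $M$ is closed and connected, $R\ge6$ and $\A(M,g)>2\pi$, then $M$ is orientable and $H_2(M;\Z_2)=0$.
\end{lemm}

\begin{proof}
A two-sided stable minimal surface, even an immersed one, has area at most $4\pi/3$. Minimizing area in homology shows that $H^1(M;\Z)=0$, so $M$ is orientable. Minimizing in isotopy classes \cite{MSY} shows that $M$ is irreducible. It remains to exclude non-orientable surfaces.

Suppose there is one. Until it is discarded, one component of the flow with surgery is diffeomorphic to $M$. Let $\beta(t)$ be the least area of a non-orientable surface of least genus in that component. By \cite[Propositions 3.6, 4.6 and A.1]{MN}, $\beta$ is attained by a stable minimal surface, $\beta+8\pi t$ is nondecreasing between surgeries, and $\beta\min R\le C_M$ with $C_M$ depending only on the topology.

After cutting and capping, the minimizer avoids the caps. This follows from Lemma \ref{neck}, because it cannot lie in a ball. So cutting and capping does not decrease $\beta$. The component is discarded by time $1/4$, and hence $\beta(0)\le2\pi+C_M/\Lambda$. For large $\Lambda$ this contradicts $\A>2\pi$.
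\end{proof}

Kleiner and Lott \cite{KL1} proved that increasingly precise flows with surgery subconverge, smoothly on the sublevel sets of $R$, to a {\it singular Ricci flow} $\M$. This is a smooth spacetime with time slices $\M_t$ and $\M_0=(M,g)$. The integral curves of its time vector field are called {\it worldlines}. We need the following properties.
\begin{itemize}
\item[(s1)] $R$ is a proper function on $\M$, and $R\ge6/(1-4t)$.
\item[(s2)] $\M$ has bounded geometry at the parabolic scale $R^{-1/2}$, with constants depending on $\M$ \cite{KL1}. In particular $|\Rm|=O(R)$, $|\nabla R|=O(R^{3/2})$ and $|\nabla^2R|+|\partial_tR|=O(R^2)$.
\item[(s3)] $\M_t$ is compact for almost every $t$ \cite[Theorem 1.4]{KL2}.
\item[(s4)] For each $w>0$ there are $\bar r,\tau,K>0$, independent of $\M$, as follows. Suppose $r\le\bar r\sqrt t$ and $B(x,r)\Subset\M_t$ has $|\Rm|\le r^{-2}$ and volume at least $wr^3$. Then the worldlines through $B(x,r/5)$ exist on $[t-\tau r^2,t]$, and $|\Rm|\le Kr^{-2}$ along them.
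\end{itemize}
Property (s4) is Perelman's \cite[Corollary 6.8]{P2} (see \cite[Corollary 88.1]{KL}), combined with Hamilton--Ivey pinching and passed to the limit.

Put $T=1/4-\e$ and $t_0=1/6$. A component of $\M_t$ {\it precedes} $x\in\M_T$ if a path parametrized by time joins it to the component of $x$. We say that $\M$ satisfies the {\it $(*)_\e$-condition} if there is a point $x_T\in\M_T$ such that every compact component of $\M_{t_0}$ that precedes $x_T$ and has $\ric>0$ is diffeomorphic to $S^3$.

\begin{prop}\label{survival}
If $R\ge6$ and $\A(M,g)\ge4\pi(1-\e)$ with $0<\e\le1/100$, then $\M$ satisfies the $(*)_\e$-condition.
\end{prop}

\begin{proof}
By Lemma \ref{topology}, $M$ and all its connected summands have $H_2(\,\cdot\,;\Z_2)=0$. There is no stable minimal surface at time zero, so $\omega(M,g)\ge4\pi(1-\e)$. For $t\le T$,
$$a(t):=4\pi(1-\e)-16\pi t\ge\frac{16\pi}{\kappa(t)}+\frac{4\pi\e}3.$$
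Take $\Lambda$ large in terms of $\e$. Apply Lemma \ref{smooth} between surgeries, and Lemma \ref{surgery} to one neck at a time. We obtain a component with $\omega\ge a(t)$ at each time $t\le T$, each descending from the earlier ones. It is never discarded, because Theorem \ref{tangle} and \eqref{hersch} give it a point with $R\le32\pi/a(T)\le3/\e$. Let $x_T\in\M_T$ be a limit of such points at time $T$.

Let $N\subset\M_{t_0}$ be a compact component that precedes $x_T$ and has $\ric>0$. Surgery never joins components, so $N$ is the limit of the components chosen at time $t_0$. Multiply its metric by $3$. Then $R\ge6$ and $\omega(N)\ge4\pi(1-3\e)$. By Theorem \ref{tangle}, every minimal surface in $N$ has at least this area.

If $N$ had Heegaard genus at least two, it would contain a minimal surface of area at most $2\pi$ \cite[Theorems 3.4 and 4.4]{MN}. Suppose the genus is one. On an index one torus in positive Ricci curvature, the metric $(|A|^2+\ric(\nu,\nu))g_\Sigma$ has $\lambda_1\ge1$. Nadirashvili's bound $\lambda_1\cdot\mathrm{area}\le8\pi^2/\sqrt3$ \cite{N} then gives
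$$\int_\Sigma\big(R-\ric(\nu,\nu)\big)=\int_\Sigma\big(|A|^2+\ric(\nu,\nu)\big)\le\frac{8\pi^2}{\sqrt3}.$$
With this constant in place of $16\pi$, the proofs of \cite[Proposition 4.2 and Theorem 4.4]{MN} give a minimal torus in $N$ of area at most $2\pi^2/\sqrt3<4\pi(1-3\e)$. Hence $N\cong S^3$.
\end{proof}

\section{Ricci flow and integral estimates}\label{integral}

In this section $\M$ satisfies the $(*)_\e$-condition, and $\e$ is smaller than a universal constant. The letters $C$ and $c$ denote universal constants, whereas $O(\cdot)$ may depend on $\M$. Let
$$\Box=\partial_t-\Delta,\quad\Box^*=-\partial_t-\Delta+R,\quad\lambda=\frac2{1-4t},\quad E=\ric-\lambda g.$$
Then $R\ge3\lambda$ and $\lambda'=2\lambda^2$. With $\Delta_L$ the Lichnerowicz Laplacian,
\begin{equation}\label{evolution}
\partial_tE=\Delta_LE+2\lambda E,\qquad\Box(R-3\lambda)=2|E|^2+4\lambda(R-3\lambda).
\end{equation}
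We use cutoffs $\chi=\chi_0(R/\Lambda)$, where $0\le\chi_0\le1$ has compact support and equals $1$ on $[0,1]$. They have compact support by (s1). By (s2), $|\nabla\chi|^2+|\Box\chi|=O(R)\mathbf 1_{\{R\ge\Lambda\}}$ uniformly in $\Lambda$.

Conjugate heat flows on singular Ricci flows were studied by Lai \cite{Lai}. The proof of \eqref{poincare} below follows Hein and Naber \cite{HN}.

\begin{lemm}\label{measure}
There is a solution $u\ge0$ of $\Box^*u=0$ on $\M_{[0,T]}$ such that the measures $d\mu_t=u\,dV_t$ have mass one and $\iint R^2\,d\mu\,dt<\infty$. If $\M_s$ is compact, then $\mu_s$ is supported on a single component, which precedes $x_T$, and
\begin{equation}\label{poincare}
\int\phi^2\,d\mu_s\le\int|\nabla\phi|^2\,d\mu_s+\Big(\int\phi\,d\mu_s\Big)^2\quad\text{for all }\phi\in C^\infty(\M_s).
\end{equation}
\end{lemm}

\begin{proof}
Let $\mu_T$ be a probability measure given by a smooth log-concave bump in a tiny coordinate ball around $x_T$. Its Poincar\'e constant is then at most $1/2$. Exhaust $\M_{[0,T]}$ by finite stacks of compact product regions. On each stack solve $\Box^*u=0$ backward with zero lateral data, extending by zero and restricting when passing from one product to the next. These solutions are uniformly bounded, and we take a subsequential limit. It vanishes on the components that do not precede $x_T$.

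We have $\Box R=2|\ric|^2$, and all boundary terms have a favorable sign. Hence
$$\int R\,d\mu_t+2\int_t^T\!\!\int|\ric|^2\,d\mu\,dt\le\int R\,d\mu_T.$$
Suppose $\psi=O(R)$, $|\nabla\psi|=O(R^{3/2})$ and $\Box\psi=O(R^2)$. Then $\Box(\chi\psi)-\chi\Box\psi=O(R^2)\mathbf 1_{\{R\ge\Lambda\}}$, and letting $\Lambda\to\infty$ gives
\begin{equation}\label{parts}
\int\psi\,d\mu_t-\int\psi\,d\mu_s=\int_s^t\!\!\int\Box\psi\,d\mu\,dt.
\end{equation}
Taking $\psi=1$ shows that the mass is one.

The same construction, run forward, gives a bounded solution of $\Box w=0$ with $w=\phi$ at time $s$. By (s2) and interior estimates, \eqref{parts} applies to $w$, $w^2$ and $|\nabla w|^2$. Since $\Box|\nabla w|^2=-2|\nabla^2w|^2$, the integral $\int|\nabla w|^2d\mu_t$ is nonincreasing. Therefore
$$\mathrm{Var}_{\mu_s}\phi=\mathrm{Var}_{\mu_T}w+2\int_s^T\!\!\int|\nabla w|^2\,d\mu\,dt\le\Big(\frac12+2T\Big)\int|\nabla\phi|^2\,d\mu_s.$$
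This proves \eqref{poincare}, which forces the support to be connected.
\end{proof}

Where $u>0$, write $u=e^{-f}$ and $q=2\Delta f-|\nabla f|^2+R$. Set
$$e(t)=\int\big(|E|^2+|\nabla^2f|^2+|\nabla f|^4\big)\,d\mu_t.$$

\begin{prop}\label{energy}
We have $\int_0^{1/5}e(t)\,dt\le C\e$. Moreover, if $q\le C_0$ at time $t_0$, then $q\le C_0$ at all earlier times.
\end{prop}

\begin{proof}
On $\{u>0\}$ we have Perelman's identity $\Box^*(qu)=-2|\ric+\nabla^2f|^2u$ \cite{P1}. It extends across the zeros of $u$ before time $T$, as follows. In a small product neighborhood, the strong maximum principle shows that the zero set has the form $\{t\ge t_*\}$. So $u\to0$ locally in $C^2$ as $t\uparrow t_*$. For nonnegative functions, $|\nabla u|^2/u$ is locally controlled by the $C^2$ norm. Hence $qu=-2\Delta u+|\nabla u|^2/u+Ru$ tends to zero. Thus, for compactly supported $\varphi\ge0$ and $s<t<T$,
\begin{equation}\label{perelman}
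\int\varphi q\,d\mu\,\Big|_s^t=\int_s^t\!\!\int\big(q\,\Box\varphi+2\varphi|\ric+\nabla^2f|^2\big)\,d\mu\,dt.
\end{equation}

Let $\xi$ be the product of $\chi$ and a fixed cutoff in time that vanishes near $T$. On each slice, $\int\xi^4|\nabla f|^4d\mu=\int\mathrm{div}(\xi^4|\nabla f|^2\nabla f)\,d\mu$. Young's inequality gives
\begin{equation}\label{four}
\int\xi^4|\nabla f|^4\,d\mu\le C\int\big(\xi^4|\nabla^2f|^2+|\nabla\xi|^4\big)\,d\mu.
\end{equation}
Put $I=\iint\xi^4|\nabla^2f|^2d\mu\,dt$. Since $|\Box\xi^4|=O(\xi^2R)$ and $R\in L^2(d\mu\,dt)$, \eqref{perelman} and \eqref{four} give $I=O(1+\sqrt I)$, uniformly in $\Lambda$. So $\nabla^2f$, $|\nabla f|^2$ and $q$ belong to $L^2(d\mu\,dt)$ away from $t=T$. In particular $\iint|q\,\Box\chi|\,d\mu\,dt\to0$ there as $\Lambda\to\infty$.

The function $(q-C_0)_+u$ is a weak subsolution for $\Box^*$. Testing it against $\chi$ and letting $\Lambda\to\infty$ proves the second assertion.

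On compact slices let $\mathcal F=\int q\,d\mu=\int(R+|\nabla f|^2)\,d\mu=\int(R+\Delta f)\,d\mu$. By (s3) and \eqref{perelman}, $\mathcal F$ extends to a positive locally absolutely continuous function on $[0,T)$, with
$$\mathcal F'=2\int|\ric+\nabla^2f|^2\,d\mu\ge\frac23\mathcal F^2.$$
Hence $\mathcal F(t)\le\frac3{2(T-t)}$. Since $3\lambda=\frac3{2(1/4-t)}$, we get
$$0\le\int(R-3\lambda)\,d\mu_t\le\mathcal F-3\lambda\le C\e\qquad\text{for }t\le1/5.$$
By \eqref{evolution} and \eqref{parts}, this gives $\int_0^{1/5}\!\int|E|^2d\mu\,dt\le C\e$. The identity
$$(\mathcal F-3\lambda)'=2\int|E+\nabla^2f|^2\,d\mu+4\lambda(\mathcal F-3\lambda)$$
gives the same bound for $E+\nabla^2f$. Finally use \eqref{four} with $\xi=1$ on the compact slices.
\end{proof}

\begin{prop}\label{round}
The support of $\mu_{t_0}$ is a compact component of $\M_{t_0}$. It can be identified with $S^3$ so that, at time $t_0$,
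$$\Big\|\frac{g(t_0)}{1-4t_0}-\bar g\Big\|_{C^2}\le C\sqrt\e,\qquad u\ge c,\qquad q\le C.$$
\end{prop}

\begin{proof}
By (s3) and the maximal inequality, there is $s\in(0,1/20)$ with $\M_s$ compact and $\int_s^{s+h}e\le C\e h$ for all $0<h\le1/5-s$. Let $N$ be the support of $\mu_s$. By (s1) it evolves as a closed smooth Ricci flow while its curvature stays bounded, and it keeps all the mass of $\mu$.

Let $\theta=C_1\sqrt\e\le1$, with $C_1$ to be chosen. Suppose there is a first time $t=s+h\le1/5$ at which $h\max_N|E|=\theta$. On $[t-h/2,t]$ we have $|E|\le2\theta/h$ and $|\Rm|\le C/h$. Shi's estimates and the linear equation in \eqref{evolution} give $|\nabla E|\le C\theta h^{-3/2}$ and $|\partial_tE|\le C\theta h^{-2}$ on $[t-h/4,t]$. So at every $t'\in[t-ch,t]$ we have $|E|\ge\theta/(2h)$ on a ball of radius $c\sqrt h$. Choose such a $t'$ with $\M_{t'}$ compact and $e(t')\le C\e$. Proposition \ref{volume} gives
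$$C\e\ge e(t')\ge c\,\theta^2h^{-2}h^{7/4}\ge c\,C_1^2\e.$$
This is false if $C_1$ is large.

Thus $N$ evolves smoothly up to time $1/5$, and $|\nabla^jE|\le C_j\sqrt\e$ on $[1/8,1/5]$. The $(*)_\e$-condition gives $N\cong S^3$, and Klingenberg's estimate bounds its injectivity radius from below. Since $\mu$ has mass one, the bounds on $u$ and $q$ follow from the parabolic Harnack inequality and interior estimates.

By compactness, $g(t_0)/(1-4t_0)$ is isometric to $\bar g+k$ with $k$ small in $C^4$. By Ebin's slice theorem we may assume $\mathrm{div}_{\bar g}k=0$. The linearization of $\ric-2g$ at $\bar g$, coupled with the divergence, is elliptic. It is also injective, because the sphere has no infinitesimal Einstein deformations. Schauder estimates give $\|k\|_{C^{2,\alpha}}\le C\sqrt\e+C\|k\|_{C^{2,\alpha}}^2$, and the last term can be absorbed.
\end{proof}

\section{Stability results}\label{stability}

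We keep the setting of Section \ref{integral}. For $y\in S^3\subset\M_{t_0}$ and $t\le t_0$, let $(y,t)$ be the point at time $t$ on the worldline of $y$. Put
$$D(y,t)=\int_t^{t_0}|E|(y,s)\,ds,$$
with $D=\infty$ if $(y,t)$ does not exist. The normalized metric $\tilde g(t)=g(t)/(1-4t)$ satisfies
\begin{equation}\label{normalized}
\partial_t\tilde g=-\frac{2E}{1-4t},\qquad e^{-2D}\tilde g(t_0)\le\tilde g(t)\le e^{2D}\tilde g(t_0).
\end{equation}
By Propositions \ref{energy} and \ref{round},
$$-\partial_tf=\tfrac12\big(q+R-|\nabla f|^2\big)\le C+|E|.$$
So on $\{D\le2\}$ we have $u\ge c$ and $c\bar g\le g(t)\le C\bar g$. Define $F$ on $S^3\times[0,t_0]$ to be $|E|$ on that set and zero elsewhere. Proposition \ref{energy} becomes an estimate on the round sphere:
\begin{equation}\label{F}
\int_0^{t_0}\|F(\cdot,t)\|_{L^2}^2\,dt\le C\e.
\end{equation}
Below, $\bar B$, $\bar\nabla$ and $\bar\Delta$ refer to $\bar g$.

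\begin{lemm}\label{local}
There is a universal $\sigma\in(0,1/4)$ as follows. Let $0<t\le t_0$, and suppose $D(\cdot,t)\le1$ and $|E|(\cdot,t)\le1/t$ on $\bar B(y,\sqrt t)$. Then $(y,s)$ exists for $s\in[(1-\sigma)t,t]$, and
\begin{equation}\label{mean}
\sum_{j=0}^2t^{j/2}|\nabla^jE|(y,s)\le Ct^{-5/2}\int_{t/2}^t\int_{\bar B(y,\sqrt t)}F.
\end{equation}
\end{lemm}

\begin{proof}
For $r=c\sqrt t$, the $g(t)$-ball of radius $r$ about $(y,t)$ is relatively compact in $\bar B(y,\sqrt t)$. It satisfies the hypotheses of (s4) with a universal $w$. We obtain a noncollapsed backward parabolic neighborhood of size comparable to $\sqrt t$ on which $|\Rm|\le C/t$. After shortening it by a universal factor, we have $D\le2$ on it, so $F=|E|$ there. Now \eqref{mean} is the interior estimate for the linear equation in \eqref{evolution}, whose coefficients are controlled by Shi's estimates.
\end{proof}

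\begin{thm}\label{flow}
Suppose $R\ge6$ on $(M,g)$ and $\M$ satisfies the $(*)_\e$-condition. For every $\eta\in(0,1/2]$ there is a spherical model with
$$|\hat g-\bar g|\le\eta,\qquad\|\hat g-\bar g\|_{H^1}^2+\eta^2\,\capa(Z)\le C\e.$$
\end{thm}

\begin{proof}
We may assume that $\e/\eta^2$ is small, since otherwise the trivial model works. Consider the lower semicontinuous function
$$\zeta=\int_0^{t_0}e^{t\bar\Delta}F(\cdot,t)\,dt.$$
For each eigenvalue $\ell\ge0$ of $-\bar\Delta$ we have $(1+\ell)\int_0^{t_0}e^{-2\ell t}dt\le1$. So \eqref{F} and the Cauchy--Schwarz inequality give $\|\zeta\|_{H^1}^2\le C\e$. Let $G$ be the compact set $\{\zeta\le c_1\eta\}$, where $c_1$ is a small universal constant.

Put $t_k=(1-\sigma)^kt_0$, and fix $A$ with $A\sqrt{1-\sigma}+1\le A$. For $x\in G$ let $B_k=\bar B(x,A\sqrt{t_k})$.

\medskip

{\bf Claim.} On $B_{k+1}\times[t_{k+1},t_k]$ the estimate \eqref{mean} holds with $t=t_k$. Moreover, $D\le Cc_1\eta$ and $|\nabla^jE|\le Cc_1t_k^{-1-j/2}$ there, for $j\le2$.

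\medskip

Let $b_k=t_k^{-3/2}\int_{t_k/2}^{t_k}\int_{B_k}F$. The heat kernel of $S^3$ based at $x$ is at least $ct_k^{-3/2}$ on the domain of integration, and the time intervals have bounded overlap. Hence $\sum b_k\le C\zeta(x)\le Cc_1\eta$.

Assume that $D\le C\sum_{i<k}b_i$ and $|E|\le1/t_k$ on $B_k$ at time $t_k$. This holds for $k=0$. If $y\in B_{k+1}$ then $\bar B(y,\sqrt{t_k})\subset B_k$, so Lemma \ref{local} applies. The right side of \eqref{mean} is at most $Cb_k/t_k$. For small $c_1$ this gives the assumption for $k+1$, and the claim follows by induction.

\medskip

Along the worldline of $x\in G$, the integral $\int R\,dt$ is finite and $|\partial_t\log R|=O(R)$. So $R$ is bounded, and by (s1) the worldline reaches $\M_0$. Following worldlines thus embeds a neighborhood of $G$ in $M$, and the induced metric is $\tilde g(0)$.

We now extend this metric to $S^3$. Choose smooth functions $0\le\chi_k\le1$, equal to $1$ near $G$ and supported in its open $\sqrt{t_{k+1}}$-neighborhood, with $|\bar\nabla^j\chi_k|\le Ct_k^{-j/2}$ for $j\le2$. Set $X_t=2\chi_kE(\cdot,t)/(1-4t)$ for $t\in(t_{k+1},t_k]$. For large $n$ define
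$$\hat g=\tilde g(t_0)+\int_{t_n}^{t_0}X_t\,dt+\chi_n\big(\tilde g(0)-\tilde g(t_n)\big).$$
This tensor is smooth. By \eqref{normalized} it equals $\tilde g(0)$ on an open neighborhood of $G$. Let $Z$ be the complement of that neighborhood. Since $\zeta>c_1\eta$ near $Z$, we have $\capa(Z)\le C\e/\eta^2$.

The last term of $\hat g$ is $O(\sqrt{t_n})$ in $C^1$, so it is negligible. By the claim, the middle term is pointwise at most $Cc_1\eta$. Together with Proposition \ref{round}, this gives $|\hat g-\bar g|\le\eta$.

It remains to bound the middle term in $H^1$. The tensor $\Gamma=\nabla-\bar\nabla$ has a time derivative that is linear in $\nabla E$. Integrating the bounds of the claim from $t_0$ gives $|\Gamma|\le Ct^{-1/2}$ and $|\bar\nabla\Gamma|\le Ct^{-1}$ on the support of $X_t$. So \eqref{mean} also holds there with $\bar\nabla$ in place of $\nabla$. Square it, integrate, and use \eqref{F} to get
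$$\int_0^{t_0}\big(\|X_t\|_{L^2}^2+t^2\|X_t\|_{H^2}^2\big)\,dt\le C\e.$$
Let $X_t^\ell$ be the component of $X_t$ in the eigenspace of $1+\bar\nabla^*\bar\nabla$ with eigenvalue $\ell$. Since $\int_0^\infty\ell\,(1+t^2\ell^2)^{-1}dt=\pi/2$,
$$\ell\,\Big\|\int_{t_n}^{t_0}X_t^\ell\,dt\Big\|_{L^2}^2\le\frac\pi2\int_0^{t_0}(1+t^2\ell^2)\|X_t^\ell\|_{L^2}^2\,dt.$$
Summing over $\ell$ gives $\|\hat g-\bar g\|^2_{H^1}\le C\e$.
\end{proof}

\begin{lemm}\label{zero}
If $\D(M,g)=0$, then $(M,g)$ is the unit sphere.
\end{lemm}

\begin{proof}
Let $(\hat g,Z)$ be a spherical model with $\capa(Z)<\gamma\le1$. Choose a smooth $0\le\chi\le1$ that vanishes near $Z$ and has $\|1-\chi\|_{H^1}^2\le\gamma$. Extending by zero, we regard $\chi$ as a function on $M$.

Put $k=\hat g-\bar g$ and $\Gamma=\hat\nabla-\bar\nabla$, so that $|\Gamma|\le C|\bar\nabla k|$. On the support of $\chi$, the tensor $E=\ric_g-2g$ is the sum of $-2k$ and contractions of $\hat\nabla\Gamma$ and $\Gamma\otimes\Gamma$. Pairing with $\chi E$ and integrating by parts gives
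\begin{equation}\label{lower}
\int_M\chi|E|^2\le C\|E\|_{C^1(M)}\big(\|k\|_{H^1}+\|k\|_{H^1}^2\big).
\end{equation}
Let $\gamma$ and $\|k\|_{H^1}$ tend to zero. By the Poincar\'e inequality of $M$, we have $\chi\to1$ in $L^2(M)$. Hence $E=0$ and $\vol(M)=2\pi^2$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
By \cite[Theorem 1.1]{MN} we may write $W=4\pi(1-\e)$ with $\e>0$. Since $\D\le2\pi^2$, we may assume that $\e$ is small. The proof of \cite[Theorem 4.4]{MN} shows that the smooth Ricci flow exists for $t<W/16\pi$, and hence beyond $T$. So the $(*)_\e$-condition holds. Theorem \ref{flow} with $\eta=1/2$ gives $\D\le C\e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Proposition \ref{survival}, Theorem \ref{flow} and the bound $\D\le2\pi^2$ give $\D\le C\e$ whenever $\e>0$ and $\A\ge4\pi(1-\e)$. If $\D>0$, it follows that $\A<4\pi-c\,\D$. If $\D=0$, use Lemma \ref{zero} and take an equator.
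\end{proof}

Corollary \ref{main4} follows from Proposition \ref{survival}, Theorem \ref{flow} and Proposition \ref{trim}, the last two applied with a small multiple of $\eta$. The optimality of its exponent is shown next.

\section{Sharpness}\label{examples}

\begin{proof}[Proof of Theorem \ref{main3}]
(i) Let $g_\delta$ be the Berger metric with Hopf fibers stretched by $1+\delta$, rescaled so that $R=6$. Its minimal spheres are the equators, which are all congruent (see \cite{T}). By Allard's theorem, for small $\delta$ every minimal surface of area at most $4\pi$ is a sphere. So $\A=W$ is the area of an equator. This is a smooth function of $\delta$ with a maximum at $0$, and hence $4\pi-\A\le C\delta^2$.

On the other hand, $E=\ric-2g_\delta$ satisfies $|E|\ge c|\delta|$ and $\|E\|_{C^1}\le C|\delta|$. If $\capa(Z)$ is small, then $\int\chi\ge1$ in \eqref{lower}. Therefore $\|\hat g-\bar g\|_{H^1}\ge c|\delta|$.

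\medskip

(ii) We attach two deep wells to a de Sitter--Schwarzschild band. For small $m>0$, let $r_m$ be the largest root of $r-r^3=2m$. Choose a smooth nondecreasing function $\mathfrak m$ such that
\begin{itemize}
\item $\mathfrak m=m(r/r_m)^3$ near $0$, and $\mathfrak m=m$ for $r\ge3m$;
\item $m(r/r_m)^3\le\mathfrak m<(r-r^3)/2$ on $(0,r_m)$;
\item $\int_m^{2m}V^{-1/2}dr>6$, where $V=1-r^2-2\mathfrak m/r$.
\end{itemize}
The last condition holds if $\mathfrak m$ is close enough to its upper bound on $[m,2m]$. Doubling $V^{-1}dr^2+r^2g_{S^2}$ across $r=r_m$ gives a smooth metric $g_m$ on $S^3$ with $R=6+4\mathfrak m'/r^2\ge6$.

By the maximum principle, every minimal surface meets $\{r=r_m\}$. As $m\to0$ the metrics converge smoothly to $\bar g$ away from the poles. The monotonicity formula in a hemisphere then shows that every minimal surface has area at least $2\pi-o(1)>4\pi/3$, so none is stable. Since $V\le1-r^2/r_m^2$, we have $g_m\ge r_m^2\bar g$, and tangles for $r_m^2\bar g$ restrict to tangles of the same order for $g_m$. Theorem \ref{tangle} gives
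$$\A(S^3,g_m)=\omega(S^3,g_m)\ge4\pi r_m^2\ge4\pi-Cm.$$

Let $Y$ be a connected smooth region of $g_m$-diameter at most $6$ and volume at least $6$. Its part in $\{r\le3m\}$ has volume at most $Cm^2$, and $\{r\ge3m\}$ has volume less than $20$. So $Y$ covers a quarter of some rotation sphere with $r\ge3m$. By the diameter bound, $Y$ misses $\{r=m\}$. Hence a quarter of the meridians meet $\partial Y$ within $\{r\ge m\}$, and
$$|\partial Y|\ge\pi m^2.$$
This shows that the exponent in Corollary \ref{main4} is optimal.

Finally, suppose a spherical model of $g_m$ has $\capa(Z)<\gamma$ with $\gamma$ small. Proposition \ref{trim} with $\eta=1$ produces such a region $Y$ with $|\partial Y|\le C\gamma^2$. So $\gamma\ge cm$.
\end{proof}

\appendix

\section{Volume estimates}

This is a weighted form of the comparison argument of Petersen and Wei \cite{PW}. The use of Voronoi cells follows Aubry \cite{A}.

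\begin{prop}\label{volume}
Let $(N^3,g)$ be closed and connected, and let $d\mu=e^{-f}dV$ be a probability measure satisfying \eqref{poincare}. Let $Q\ge0$ be a continuous function with $\ric+\nabla^2f-2\,df\otimes df\ge-Qg$. There is a universal $c>0$ such that, if $\int Q^2d\mu\le c$, then
$$\mu(B(x,r))\ge c\,r^{7/2}\quad\text{for all }x\in N\text{ and }r\le1.$$
\end{prop}

In Section \ref{integral} we take $Q=|E|+|\nabla^2f|+2|\nabla f|^2$, so $\int Q^2d\mu\le Ce(t)$.

\begin{proof}
Put $r_0=2^8$. Let $S$ be star-shaped about $x$, with $B(x,r_0/2)\subset S\subset B(x,r_0)$. Let $J$ be the density of $\mu$ in polar coordinates about $x$, and set $p=J'/J$. The Bochner formula gives $p'+\frac25p^2\le Q$ up to the cut locus. The function $\psi=(p-\frac5{2r})_+$ vanishes near $r=0$ and satisfies
$$\psi'+\tfrac25\psi^2+\tfrac2r\psi\le Q.$$
Multiply by $\psi^2J$ and integrate by parts along each ray. Since $\frac25-\frac13=\frac1{15}$, we get $\int_S\psi^4d\mu\le15\int_SQ\psi^2d\mu$. Hence $\int_S\psi^4d\mu\le225\,e_S$, where $e_S=\int_SQ^2d\mu$.

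Let $v(r)=\mu(S\cap B(x,r))$. Integrating $(rJ)'\le\frac72J+r\psi J$ gives
$$(r^{-7/2}v)'\le r^{-7/2}\int_{S\cap B(x,r)}\psi\,d\mu\le Cr^{-7/2}e_S^{1/4}v^{3/4}.$$
So the derivative of $(r^{-7/2}v)^{1/4}$ is at most $Ce_S^{1/4}r^{-7/8}$, which is integrable at $0$. Thus there is $C_2$ such that $\mu(S)\ge C_2e_S$ implies
\begin{equation}\label{doubling}
v(r)\ge2^{-4}(r/r_0)^{7/2}\mu(S)\qquad\text{for }r\le r_0.
\end{equation}
In that case, apply \eqref{poincare} to the linear cutoff between the radii $r_0/4$ and $r_0/2$. We get $2^{-11}\mu(S)\le2^{-12}\mu(S)+\mu(S)^2$, that is, $\mu(S)\ge2^{-12}$.

Take $c<2^{-12}/C_2$. Among the Voronoi cells of a maximal $r_0$-separated set, one has $e_S\le c\,\mu(S)$. So some ball of radius $r_0$ has measure at least $2^{-12}$. Taking $S=B(x,r_0)$ shows that no such ball has measure in $[C_2c,2^{-12})$. By continuity in $x$, all of them have measure at least $2^{-12}$. Now \eqref{doubling} finishes the proof.
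\end{proof}

\section{Sets of small capacity}

The next statement is a spherical variant of a step in \cite{DS}.

\begin{prop}\label{trim}
For every $\eta>0$ there is $C_\eta$ as follows. If $\capa(Z)<\gamma\le1/C_\eta$, there is a compact connected smooth region $Y\subset S^3\setminus Z$ with
$$|\partial Y|+\vol(S^3\setminus Y)\le C_\eta\gamma^2,$$
whose length metric satisfies $d_Y\le d_{S^3}+\eta$.
\end{prop}

\begin{proof}
Take a smooth $\zeta\ge1$ near $Z$ with $\|\zeta\|_{H^1}^2\le\gamma$. The Sobolev inequality gives $\vol\{\zeta>1/2\}\le C\gamma^3$, so $\int_{\{\zeta>1/2\}}|\nabla\zeta|\le C\gamma^2$. By the coarea formula, some regular sublevel set $Y_0\subset S^3\setminus Z$ has $|\partial Y_0|+\vol(S^3\setminus Y_0)\le C\gamma^2$. By Crofton's formula, the pairs $(x,y)$ whose minimizing segment leaves $\mathrm{int}\,Y_0$ have measure at most $C\gamma^2$.

Fix a small $\delta>0$. Cover $S^3$ by finitely many balls of radius $\delta^2$, and choose a random point $x_i$ in each. For small $\gamma$, Markov's inequality gives a choice with two properties. All segments $x_ix_j$ lie in $\mathrm{int}\,Y_0$. So do all segments $x_iy$, except for $y$ in a set of volume at most $C_\delta\gamma^2$.

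Thus $w=\min\{3\delta,\min_id_{Y_0}(\cdot,x_i)\}$ is less than $\delta$ outside a set of that volume. Apply the coarea formula to a smoothing of $w$, and round the corners of a suitable sublevel set. This gives a compact smooth region $Y_1\subset\{w<3\delta\}\cap\mathrm{int}\,Y_0$ with $|\partial Y_1|+\vol(S^3\setminus Y_1)\le C_\delta\gamma^2$.

Choose a finite $\delta$-net for the length metric of $Y_1$. Join each of its points to some $x_i$ by a path in $\mathrm{int}\,Y_0$ of length at most $4\delta$. Form $Y$ by adding to $Y_1$ thin tubes, of negligible area, around these paths and around the segments $x_ix_j$ of length at most $\delta$, and then smoothing. Every point of $Y$ is within $d_Y$-distance $6\delta$ of some $x_i$. Dividing a geodesic into steps of length about $\delta/2$ shows that $d_Y(x_i,x_j)\le d_{S^3}(x_i,x_j)+C\delta$. It suffices to take $\delta$ to be a small multiple of $\min\{\eta,1\}$.
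\end{proof}

\end{document}
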